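\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, fullpage, hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}

\title[Equidistribution of strings of consecutive primes]{Equidistribution of strings of consecutive primes to almost all prime moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $m \ge 2$, and let $p_n$ be the $n$th prime. The strings $(p_n,\ldots,p_{n+m-1})$ are conjectured to be equidistributed among the $\phi(q)^m$ patterns of reduced classes modulo $q$. We prove unconditionally that the strings with $p_n \le x$ are equidistributed, in total variation, modulo almost all primes $q \le Q$, provided $Q \to \infty$ and $Q = o(\log x)$. This range cannot be enlarged. Among fixed prime moduli, at most $2\epsilon^{-2}m\log 3m$ miss equidistribution by more than $\epsilon$. We also give an asymptotic formula, for almost all prime moduli, for the number of pairs of congruent consecutive primes in short intervals. The proofs combine Selberg's sieve, entropy, and a large sieve for prime moduli.
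\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $m \ge 2$. By a \emph{pattern} modulo $q$ we mean an $m$-tuple $\ba = (a_1,\ldots,a_m)$ of reduced residue classes, and we put
\[
\pi(x;q,\ba) := |\{n : p_n \le x \text{ and } p_{n+i-1} \equiv a_i \bmod q \text{ for } 1 \le i \le m\}|.
\]
The basic conjecture about the residues of consecutive primes is that
\begin{equation}\label{conj}
\pi(x;q,\ba) \sim \frac{\pi(x)}{\phi(q)^m}.
\end{equation}
The question goes back at least to Knapowski and Tur\'an \cite{KT}, and \eqref{conj} is the main term in the conjecture of Lemke Oliver and Soundararajan \cite{LOS}.

Most of what is known concerns the constant patterns $(a,\ldots,a)$. Shiu \cite{S} proved that they occur infinitely often. Freiberg \cite{F} showed, for $m = 2$, that they do so with gaps smaller than any fixed multiple of $\log p_n$. Banks, Freiberg and Turnage-Butterbaugh \cite{BFTB} obtained bounded gaps for every $m$, and Maynard \cite{M} proved that $\pi(x;q,(a,\ldots,a)) \gg \pi(x)/(2q)^{\exp(Cm)}$.

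For general patterns, the strongest result appears to be that of Lau \cite{L}. If $q$ is squarefree and large in terms of $m$, then a positive proportion of the patterns occur infinitely often; for $m = 2$ the proportion obtained is about $1/2016$. These are all lower bounds, and we know of no earlier unconditional result that produces the main term in \eqref{conj}, even on average over $q$.

In this paper we prove \eqref{conj} for almost all prime moduli and almost all patterns, and we find the exact range of moduli in which this is true. Let
\[
\Delta(x;q) := \sum_{\ba} \left| \frac{\pi(x;q,\ba)}{\pi(x)} - \frac{1}{\phi(q)^m} \right|,
\]
where the sum runs over all patterns modulo $q$. Trivially $\Delta(x;q) \le 2$.

\begin{Thm}\label{T1}
Let $Q = Q(x)$ tend to infinity with $x$. Then
\[
\frac{1}{\pi(Q)} \sum_{\substack{q \le Q \\ q \text{ prime}}} \Delta(x;q) \to 0
\qquad \text{if and only if} \qquad Q = o(\log x).
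\]
More precisely, for all $Q \ge 2$ and all large $x$, this average is
\begin{equation}\label{rate}
\ll_m \pi(Q)^{-1/(2m)} + (Q/\log x)^{1/(8m)}.
\end{equation}
\end{Thm}

Suppose that $Q \to \infty$ and $Q = o(\log x)$. By Markov's inequality, for all but $o(\pi(Q))$ primes $q \le Q$, the formula \eqref{conj} holds for all but $o(\phi(q)^m)$ patterns. For the same $q$, \emph{every} set of patterns is visited with the predicted frequency, up to an error $o(1)$. For instance, the Legendre symbols $(p_n/q),\ldots,(p_{n+m-1}/q)$ take each of the $2^m$ sign patterns with frequency $2^{-m} + o(1)$.

If the moduli are fixed while $x \to \infty$, the number of exceptions is bounded, and composite moduli may be included. Let
\[
K_m := \log(2^m m!) + m - 1.
\]
The inequality $m! \le e\,m^{m+1/2}e^{-m}$ gives $K_m < m\log 3m$.

\begin{Thm}\label{T2}
Let $q_1,\ldots,q_s \ge 3$ be pairwise coprime integers.
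\begin{enumerate}
\item[(a)] We have
\[
\limsup_{x \to \infty} \sum_{j=1}^s \Delta(x;q_j)^2 \le 2K_m.
\]
\item[(b)] For each $j$, let $\chi_j$ be a nonprincipal character modulo $q_j$, and let $g_j$ be any function on $(\Z/q_j\Z)^m$ with $|g_j| \le 1$. Then
\[
\limsup_{x \to \infty} \sum_{j=1}^s \Bigg| \frac{1}{\pi(x)} \sum_{p_n \le x} g_j(p_n,\ldots,p_{n+m-1})\chi_j(p_{n+m}) \Bigg|^2 \le 4\log 6m.
\]
\item[(c)] Let $q \ge 1$ be any integer and let $0 < \epsilon < 1$. For all large $x$, the inequality
\[
\Bigg| \sum_{p_n \le x} \chi_1(p_n)\cdots\chi_m(p_{n+m-1}) \Bigg| \le \epsilon\pi(x)
\]
holds for all but $O_m(\epsilon^{-m-1})$ of the $m$-tuples of characters modulo $q$.
\end{enumerate}
\end{Thm}

None of these bounds depends on the moduli or on their number. By (a), for fixed $Q$ and large $x$, at most $2\epsilon^{-2}m\log 3m$ primes $q \le Q$ have $\Delta(x;q) > \epsilon$. This is nontrivial for strings as long as $o(Q/(\log Q)^2)$. By (b), for almost all primes $q \le Q$, the Legendre symbol of a prime cannot be predicted from the residues of its $m$ predecessors, even when $m$ is as large as $\exp(o(Q/\log Q))$.

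The constant patterns are too few to be seen by Theorem \ref{T1}. For pairs we can treat them as well, and we can impose any further condition on the primes. Given a set $\cN \subseteq \{1,\ldots,\pi(x)\}$, let $\pi_{\cN}(q,\ba)$ be the number of $n \in \cN$ counted by $\pi(x;q,\ba)$. For $m = 2$ and prime $q$, put
\[
E(\cN;q) := \max_{b \bmod q} \sum_{\substack{a \bmod q \\ q \nmid a(a+b)}} \left| \pi_{\cN}(q,(a,a+b)) - \frac{|\cN|}{\phi(q)^2} \right|.
\]

\begin{Thm}\label{T3}
Let $x$ be large. For every set $\cN \subseteq \{1,\ldots,\pi(x)\}$ and every set $\cB$ of primes not exceeding $(\log x)^{1/16}$, we have, with an absolute implied constant,
\[
\sum_{q \in \cB} E(\cN;q) \ll \pi(x)\Bigg(1 + \sum_{q \in \cB} \frac{1}{q}\Bigg)^{1/2}.
\]
\end{Thm}

Fix $\eta > 0$, and let $\cN$ consist of those $n \le \pi(x)$ with $p_{n+1} - p_n < \eta\log p_n$. Goldston, Pintz and Y{\i}ld{\i}r{\i}m \cite{GPY} proved that $|\cN| \gg_\eta \pi(x)$. Given $0 < \epsilon < 1$, apply Theorem \ref{T3} to the primes with $E(\cN;q) > \epsilon|\cN|/\phi(q)$. We find that their reciprocal sum is $O_\eta(\epsilon^{-2})$. The primes in $((\log x)^{1/16},\log x]$ also have bounded reciprocal sum, whereas the reciprocal sum of all primes up to $\log x$ tends to infinity. Hence
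\[
|\{p_n \le x : p_n \equiv p_{n+1} \equiv a \bmod q,\ p_{n+1} - p_n < \eta\log p_n\}| \sim \frac{|\cN|}{\phi(q)^2}
\]
for almost all primes $q \le \log x$, counted with weight $1/q$, and almost all $a \bmod q$. This is an asymptotic form of the theorem of \cite{F}. Taking $\cN = \{1,\ldots,\pi(x)\}$ instead, we see that for almost all primes $q$, in the same sense, the gaps $p_{n+1} - p_n$ lie in \emph{every} class modulo $q$ with frequency $(1+o(1))/q$.

The idea of the proofs is as follows. An upper bound sieve overestimates the frequency of each configuration of primes by a constant factor. This factor is lost only once, however many moduli are considered at the same time. It therefore acts as a bounded allowance of entropy, which all the moduli must share. Consecutiveness enters only through the fact that the mean gap is about $\log x$.

The ingredients have a long history. Erd\H{o}s and Ricci played sieve bounds against the mean gap to study limit points of normalized gaps; see \cite{HM}. Sieve bounds are used in \cite{GL} to show that a prime gap has large entropy. The principle that a dense set is well distributed to most moduli is that of Linnik and R\'enyi \cite{R}, and entropy is used in a similar spirit in \cite{T} and \cite{CMPSY}. Large sieve inequalities for prime moduli were first studied by Wolke \cite{W}. The proof of Theorem \ref{T3} uses the dual form of the Tur\'an--Kubilius method \cite[Chapter 4]{E}.

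\section{Preliminaries}

The theorems rest on three propositions, which we state here and prove in Sections \ref{S4} and \ref{S5}. Throughout, $x$ is large and
\[
L := \log x, \qquad N := \pi(x), \qquad k := m-1, \qquad C_m := 2^m m!.
\]
Implied constants depend at most on $m$. Sums and products over $p$ or $q$ run over primes. We write $e(t) = e^{2\pi i t}$, and $\|t\|$ is the distance from $t$ to the nearest integer.

The \emph{gap vector} of the index $n$ is $\bd(n) = (d_1(n),\ldots,d_k(n))$, where $d_i(n) := p_{n+i} - p_{n+i-1}$. By telescoping and the prime number theorem,
\begin{equation}\label{mean}
\sum_{n \le N} d_i(n) \le p_{N+i} = (1+o(1))NL \qquad (1 \le i \le k).
\end{equation}
To any vector $\bd$ of $k$ positive integers we attach the shifts
\[
h_1 := 0, \qquad h_{i+1} := d_1 + \cdots + d_i \quad (1 \le i \le k).
\]

\begin{Prop}\label{P1}
Fix an integer $M \ge 1$, a pattern $\ba$ modulo $M$, and a bounded box $B \subseteq [0,\infty)^k$ of positive volume. The number of $n \le N$ with $(p_n,\ldots,p_{n+m-1}) \equiv \ba \bmod M$ and $\bd(n)/L \in B$ is at most
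\[
(C_m + o(1))\frac{\vol(B)}{\phi(M)^m}N.
\]
\end{Prop}

The second proposition says that, once the gaps are given, the first prime of a string is well distributed to most moduli. Let $\cN$ be a set of indices $n \le N$ with $p_n > L$, and put
\[
r(\bd) := |\{n \in \cN : \bd(n) = \bd\}|, \qquad
r(\bd;q,a) := |\{n \in \cN : \bd(n) = \bd,\ p_n \equiv a \bmod q\}|.
\]
For a prime $q \le L$, the count $r(\bd;q,a)$ vanishes unless $a$ lies in
\[
G_q(\bd) := \{a \bmod q : q \nmid (a+h_1)\cdots(a+h_m)\}.
\]
If $r(\bd) > 0$ this set is nonempty, and we define
\[
\theta_q(\bd) := \sum_{a \in G_q(\bd)} \left| \frac{r(\bd;q,a)}{r(\bd)} - \frac{1}{|G_q(\bd)|} \right|.
\]
If $r(\bd) = 0$ we put $\theta_q(\bd) := 0$.

\begin{Prop}\label{P2}
Uniformly in $\cN$ and in $H \ge 1$, we have
\begin{equation}\label{r2}
\sum_{\bd \in [1,H]^k} r(\bd)^2 \ll \frac{H^kN^2}{L^{2k}}
\end{equation}
and
\begin{equation}\label{theta}
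\sum_{q \le L/4} \sum_{\bd} r(\bd)\theta_q(\bd)^2 \ll N.
\end{equation}
\end{Prop}

The third proposition is a large sieve inequality. Its point is that it is nontrivial as soon as $Q = o(H)$, with no logarithmic loss.

\begin{Prop}\label{P3}
Let $H$ be an integer and let $2 \le Q \le H$. For a complex function $f$ on $[1,H]^k \cap \Z^k$, put $\hat f(\alpha) := \sum_{\bd} f(\bd)e(\alpha\cdot\bd)$. Then
\[
\sum_{q \le Q}\ \sum_{\xi \in (\Z/q\Z)^k \setminus \{0\}} |\hat f(\xi/q)|^2 \ll \left(1 + \pi(Q)(Q/H)^{1/4}\right) H^k \sum_{\bd} |f(\bd)|^2.
\]
\end{Prop}

Finally, let $\Ent(X)$ denote the Shannon entropy of a discrete random variable $X$, with natural logarithms. We use the chain rule, the fact that conditioning does not increase entropy, and the following standard inequalities \cite{CT}.
\begin{enumerate}
\item[(E1)] If every value of $X$ has probability at most $\rho$, then $\Ent(X) \ge \log(1/\rho)$.
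\item[(E2)] $\Ent(X_1,\ldots,X_s) \le \Ent(X_1) + \cdots + \Ent(X_s)$.
\item[(E3)] $\Ent(X) \le \mathbb{E}\log(1/\lambda(X))$ for every probability mass function $\lambda$.
\item[(E4)] (Pinsker.) If $X$ takes values in a finite set $G$, then
\[
\Bigg(\sum_{a \in G} \left|\mathbb{P}(X = a) - \frac{1}{|G|}\right|\Bigg)^2 \le 2\left(\log|G| - \Ent(X)\right).
\]
\end{enumerate}

\section{Proofs of Theorems 1.1--1.3}

\subsection{The upper bound in Theorem \ref{T1}}

Here we prove \eqref{rate}, which shows that the condition $Q = o(\log x)$ is sufficient. Its necessity is proved in Section \ref{S6}. At no extra cost we work with an arbitrary set $\cN \subseteq \{1,\ldots,N\}$. Put
\[
\Delta(\cN;q) := \frac{1}{N}\sum_{\ba} \left| \pi_{\cN}(q,\ba) - \frac{|\cN|}{\phi(q)^m} \right|, \qquad
\beta := \frac{1}{\pi(Q)} + \left(\frac{Q}{L}\right)^{1/4}.
\]
We will show that
\begin{equation}\label{general}
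\frac{1}{\pi(Q)}\sum_{q \le Q} \Delta(\cN;q) \ll \beta^{1/(2m)}.
\end{equation}
Since $\Delta(\cN;q) \le 2$, we may assume that $Q \le L/4$ and $\beta \le 1$.

Let $\Lambda := \beta^{-1/(2m)}$, so that $1 \le \Lambda \le L$, and let $H := \lceil \Lambda L \rceil$. Remove from $\cN$ all $n$ for which $p_n \le L$, or $d_i(n) > H$ for some $i$. By \eqref{mean} we have removed $O(N/\Lambda)$ indices, and so each $\Delta(\cN;q)$ changes by $O(1/\Lambda)$. From now on $\cN$ is the smaller set. Proposition \ref{P2} applies to it, and $r$ is supported on $[1,H]^k$.

Describe an element of $(\Z/q\Z)^m$ by its first coordinate $a$ and its vector $\bb$ of successive differences. The number of $n \in \cN$ whose string reduces to $(a,\bb)$ is $\sum_{\bd \equiv \bb} r(\bd;q,a)$. The uniform probability measure on the patterns is within $2m/q$, in the $\ell^1$ norm, of the uniform probability measure on $(\Z/q\Z)^m$. The same bound holds for the uniform measures on $G_q(\bd)$ and on $\Z/q\Z$. The triangle inequality therefore gives
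\begin{equation}\label{split}
N\Delta(\cN;q) \le \sum_{\bd} r(\bd)\theta_q(\bd) + \sum_{\bb \bmod q} \Bigg| \sum_{\bd \equiv \bb \bmod q} r(\bd) - \frac{|\cN|}{q^k} \Bigg| + \frac{4mN}{q}.
\end{equation}

We average this over the primes $q \le Q$. By the Cauchy--Schwarz inequality and \eqref{theta}, the first term contributes $O(N\pi(Q)^{-1/2})$. So does the last, because $\sum q^{-2}$ converges. By Cauchy--Schwarz and Parseval's identity, the middle term is at most
\[
\Bigg(\sum_{\xi \ne 0} |\hat r(\xi/q)|^2\Bigg)^{1/2}.
\]
By Cauchy--Schwarz once more, Proposition \ref{P3} and \eqref{r2}, its average is
\[
\ll \Bigg(\beta H^k \sum_{\bd} r(\bd)^2\Bigg)^{1/2} \ll \beta^{1/2}\Lambda^k N.
\]
For the original set $\cN$, the left side of \eqref{general} is thus
\[
\ll \Lambda^{-1} + \beta^{1/2}\Lambda^{m-1} = 2\beta^{1/(2m)}.
\]
This proves \eqref{general}, and \eqref{rate} is the case $\cN = \{1,\ldots,N\}$. \qed

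\subsection{The proof of Theorem \ref{T2}}

Let $M := q_1\cdots q_s$, and choose $n$ uniformly from $\{1,\ldots,N\}$. Every sequence of values of $x$ tending to infinity has a subsequence along which $(p_n,\ldots,p_{n+m-1}) \bmod M$ converges in distribution. The limit is a random pattern $X$ modulo $M$, since only finitely many primes divide $M$. We claim that every such limit satisfies
\begin{equation}\label{entropy}
\Ent(X) \ge m\log\phi(M) - K_m.
\end{equation}

Fix $\delta > 0$, and consider also the integers $\lfloor d_i(n)/(\delta L) \rfloor$ for $1 \le i \le k$. By \eqref{mean}, their means are at most $(1+o(1))/\delta$, so their distributions are tight. Passing to a further subsequence, we obtain a joint limit $(X,Y_1,\ldots,Y_k)$. The $Y_i$ are nonnegative integers, and $\mathbb{E}Y_i \le 1/\delta$ by Fatou's lemma.

By Proposition \ref{P1}, each value of $(X,Y_1,\ldots,Y_k)$ has probability at most $C_m\delta^k/\phi(M)^m$. Hence (E1) gives
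\[
\Ent(X,Y_1,\ldots,Y_k) \ge m\log\phi(M) - \log C_m - k\log\delta.
\]
On the other hand, (E3) with $\lambda(y) = (1 - e^{-\delta})e^{-\delta y}$ gives $\Ent(Y_i) \le 1 - \log(1 - e^{-\delta})$. By (E2),
\[
\Ent(X) \ge m\log\phi(M) - \log C_m - k - k\log\frac{\delta}{1 - e^{-\delta}}.
\]
Letting $\delta \to 0$ proves \eqref{entropy}.

Let $X^{(j)}$ be the reduction of $X$ modulo $q_j$. These reductions determine $X$, and $\phi(M) = \prod_j \phi(q_j)$. Therefore (E2) and \eqref{entropy} give
\begin{equation}\label{budget}
\sum_{j=1}^s \left(m\log\phi(q_j) - \Ent(X^{(j)})\right) \le K_m.
\end{equation}
To deduce (a), start from a sequence along which the upper limit is attained, and apply (E4) to each term.

For (b), start again from a sequence attaining the upper limit, but use strings of length $2m$. Let $X = (X_1,\ldots,X_{2m})$ be the limit. Shifting $n$ by a bounded amount changes its distribution by $O(1/N)$. Hence all blocks of $m+1$ successive coordinates of $X$ have the same distribution. Put
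\[
\gamma_j := \log\phi(q_j) - \Ent\big(X^{(j)}_{m+1} \mid X^{(j)}_1,\ldots,X^{(j)}_m\big).
\]
By the chain rule,
\[
2m\log\phi(q_j) - \Ent(X^{(j)}) = \sum_{i=1}^{2m} \Big(\log\phi(q_j) - \Ent\big(X^{(j)}_i \mid X^{(j)}_1,\ldots,X^{(j)}_{i-1}\big)\Big).
\]
Every term on the right is nonnegative. Each term with $i > m$ is at least $\gamma_j$, as we see by conditioning only on the $m$ coordinates just before the $i$th. So \eqref{budget}, with $2m$ in place of $m$, gives
\[
\sum_{j=1}^s \gamma_j \le \frac{K_{2m}}{m} \le 2\log 6m.
\]
The character $\chi_j$ has mean zero on the reduced classes. Applying Cauchy--Schwarz, and then (E4) to the conditional distributions, we obtain
\[
\left|\mathbb{E}\,g_j\big(X^{(j)}_1,\ldots,X^{(j)}_m\big)\chi_j\big(X^{(j)}_{m+1}\big)\right|^2
\le \mathbb{E}\left|\mathbb{E}\Big(\chi_j\big(X^{(j)}_{m+1}\big) \mid X^{(j)}_1,\ldots,X^{(j)}_m\Big)\right|^2 \le 2\gamma_j.
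\]
Summing over $j$ proves (b).

For (c), let $\Lambda := 4m/\epsilon$, and let $\cN$ be the set of $n \le N$ with $\bd(n)/L \in [0,\Lambda]^k$. For large $x$, \eqref{mean} shows that $\cN$ omits at most $\epsilon N/2$ indices. Put $\mu(\ba) := \pi_{\cN}(q,\ba)/N$. By Proposition \ref{P1}, $\mu(\ba) \le 2C_m\Lambda^k/\phi(q)^m$ for large $x$. Orthogonality of characters now gives
\[
\sum_{\chi_1,\ldots,\chi_m} \Bigg|\sum_{\ba} \mu(\ba)\chi_1(a_1)\cdots\chi_m(a_m)\Bigg|^2 = \phi(q)^m\sum_{\ba}\mu(\ba)^2 \le 2C_m\Lambda^k.
\]
Each tuple violating the inequality in (c) contributes at least $\epsilon^2/4$ to the left side. Hence there are $O(\epsilon^{-m-1})$ such tuples. \qed

\subsection{The proof of Theorem \ref{T3}}

Here $m = 2$, so a gap vector is a single integer $d$. Put $z := L^{1/16}$ and $V := 1 + \sum_{q \in \cB} 1/q$. Removing the indices with $p_n \le L$ changes the sum to be estimated by $O(Lz)$, so we may suppose that Proposition \ref{P2} applies to $\cN$.

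For $q \in \cB$, let $b_q$ be a class attaining the maximum in $E(\cN;q)$, and put
\[
T_q := \sum_{d \equiv b_q \bmod q} r(d).
\]
For $d \equiv b_q \bmod q$, the set $G_q(d)$ is precisely the range of $a$ in the definition of $E(\cN;q)$. It has $q-1$ or $q-2$ elements, so $|G_q(d)|/\phi(q)^2 = 1/q + O(1/q^2)$. Hence
\begin{equation}\label{Esplit}
E(\cN;q) \le \sum_{d \equiv b_q \bmod q} r(d)\theta_q(d) + \left|T_q - \frac{|\cN|}{q}\right| + O\left(\frac{N}{q^2}\right).
\end{equation}

We treat the middle term first. For suitable signs $c_q = \pm 1$,
\[
\sum_{q \in \cB} \left|T_q - \frac{|\cN|}{q}\right| = \sum_d r(d)F(d), \qquad \text{where} \quad
F(d) := \sum_{q \in \cB} c_q\left(\mathbf{1}_{d \equiv b_q \bmod q} - \frac{1}{q}\right).
\]
Expand $F(d)^8$ as a sum of at most $z^8$ products. Each product is bounded by $1$ and has period at most $z^8$. By the Chinese remainder theorem, its mean value is zero if some prime occurs in it exactly once. Otherwise at most four distinct primes occur, and the mean value is bounded in absolute value by the product of their reciprocals. Thus, for $H \ge L$,
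\[
\sum_{d \le H} F(d)^8 \ll HV^4 + z^{16} \ll HV^4.
\]
Together with \eqref{r2} and Cauchy--Schwarz, this gives
\[
\sum_{d \le H} r(d)F(d)^4 \ll NV^2H/L.
\]

Let $I_0 := (0,L]$ and $I_j := (2^{j-1}L,2^jL]$ for $j \ge 1$. By \eqref{mean}, we have $\sum_{d \in I_j} r(d) \ll 2^{-j}N$. H\"older's inequality now shows that
\[
\sum_{d \in I_j} r(d)|F(d)| \ll (2^{-j}N)^{3/4}(2^jNV^2)^{1/4} = 2^{-j/2}NV^{1/2}.
\]
Summing over $j$, we find that the middle terms of \eqref{Esplit} contribute $O(NV^{1/2})$ in all. In particular $\sum_{q \in \cB} T_q \ll NV$.

By Cauchy--Schwarz and \eqref{theta}, the first terms of \eqref{Esplit} contribute at most
\[
\Bigg(\sum_{q \in \cB} T_q\Bigg)^{1/2}\Bigg(\sum_{q \in \cB}\sum_d r(d)\theta_q(d)^2\Bigg)^{1/2} \ll NV^{1/2}.
\]
The last terms contribute $O(N)$, and the theorem follows. \qed

\section{Proofs of Propositions 2.1 and 2.2}\label{S4}

\subsection{Auxiliary lemmas}

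Let $\nu_p(\bd)$ be the number of classes modulo $p$ occupied by $h_1,\ldots,h_m$, and define
\[
\fS_M(\bd) := \prod_{p \nmid M}\left(1 - \frac{\nu_p(\bd)}{p}\right)\left(1 - \frac{1}{p}\right)^{-m}, \qquad \fS(\bd) := \fS_1(\bd).
\]

\begin{Lem}[Selberg's sieve]\label{Lsieve}
Suppose that $M \le x^{1/2}$, that $h_m \le x^2$, and that $(a+h_i,M) = 1$ for every $i$. The number of integers $u \in (m,x]$ with $u \equiv a \bmod M$, and with $u+h_1,\ldots,u+h_m$ all prime, is at most
\[
(C_m + o(1))\left(\frac{M}{\phi(M)}\right)^m \fS_M(\bd)\frac{x/M}{(\log(x/M))^m}.
\]
The term $o(1)$ tends to zero as $x \to \infty$, uniformly in $M$, $a$ and $\bd$.
\end{Lem}

\begin{proof}
If $\fS_M(\bd) = 0$, then some $u+h_i$ is divisible by a prime $p \le m$, and there is nothing to count. Otherwise apply \cite[Theorem 5.7]{HR} to the forms $Mt + a + h_i$, with $-M < a \le 0$ and $0 < t \le x/M + 1$. Their product has no root modulo $p$ if $p \mid M$, and has $\nu_p(\bd)$ roots if $p \nmid M$. The coefficients are of size $x^{O(1)}$, so the relative error term in that theorem is $O(\log\log x/\log x)$.
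\end{proof}

The next lemma is a one-sided version of Gallagher's mean value theorem for the singular series \cite{G}.

\begin{Lem}\label{Lseries}
Let $w \ge 1$, and let $M$ be divisible by every prime $p \le w$. Let $P_1,\ldots,P_k$ be arithmetic progressions of integers in $[1,T]$, each with common difference $M$ and at least $Z \ge 1$ terms. The mean value of $\fS_M(\bd)^2$ over $P_1 \times \cdots \times P_k$ is at most
\[
1 + O\left(\frac{1}{w} + \frac{(\log 2T)^c}{Z}\right),
\]
where $c$ depends only on $m$. In particular, for all $H \ge 1$,
\begin{equation}\label{S2}
\sum_{\bd \in [1,H]^k} \fS(\bd)^2 \ll H^k.
\end{equation}
\end{Lem}

\begin{proof}
If $p$ divides none of the differences $h_j - h_i$, then $\nu_p(\bd) = m$, and the factor at $p$ is at most $1$ by Bernoulli's inequality. Every other factor is at most $(1-1/p)^{-k}$. Put
\[
g(t) := \prod_{p \mid t,\ p \nmid M}\left(1 - \frac{1}{p}\right)^{-1}, \qquad A := 2k\binom{m}{2}.
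\]
By the inequality of the arithmetic and geometric means,
\[
\fS_M(\bd)^2 \le \prod_{i < j} g(h_j - h_i)^{2k} \le \binom{m}{2}^{-1}\sum_{i < j} g(h_j - h_i)^A.
\]
Write $g(t)^A = \sum_{\ell \mid t} \psi(\ell)$. Here $\psi$ is multiplicative and supported on the squarefree integers coprime to $M$, and $0 \le \psi(p) \ll 1/p$.

Fix $i < j$ and all coordinates of $\bd$ except $d_i$. We have $h_j - h_i = d_i + \cdots + d_{j-1} \le kT$. If $(\ell,M) = 1$, then $\ell$ divides this number for a proportion at most $1/\ell + 1/Z$ of the $d_i \in P_i$. The mean value of $g(h_j - h_i)^A$ is therefore at most
\[
\sum_{\ell \le kT}\psi(\ell)\left(\frac{1}{\ell} + \frac{1}{Z}\right) \le \prod_{p > w}\left(1 + \frac{\psi(p)}{p}\right) + \frac{1}{Z}\prod_{p \le kT}(1 + \psi(p)).
\]
This proves the first assertion, and \eqref{S2} is the case $M = w = 1$.
\end{proof}

\subsection{The proof of Proposition \ref{P1}}

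Suppose first that $M$ is divisible by every prime up to $w$. The gap vectors to be counted satisfy $\bd/L \in B$ and $d_i \equiv a_{i+1} - a_i \bmod M$. They lie in a product of $k$ progressions, with $(1+o(1))\vol(B)(L/M)^k$ elements in all. By Lemma \ref{Lseries} and Cauchy--Schwarz, the mean value of $\fS_M(\bd)$ over this product is at most $1 + O(1/w) + o(1)$.

Apply Lemma \ref{Lsieve}, with $a = a_1$, to each of these vectors. Apart from the $O(1)$ indices with $p_n \le m$, the count in the proposition is at most
\[
\big(C_m + O(1/w) + o(1)\big)\left(\frac{M}{\phi(M)}\right)^m\frac{x}{ML^m}\vol(B)\left(\frac{L}{M}\right)^k
= \big(C_m + O(1/w) + o(1)\big)\frac{\vol(B)}{\phi(M)^m}N.
\]

For general $M$, put $M' := M\prod_{p \le w}p$. The pattern $\ba$ lifts to $(\phi(M')/\phi(M))^m$ patterns modulo $M'$, and only finitely many strings contain a prime dividing $M'$. Summing over the lifts gives the same bound for $M$. Since $w$ may be taken arbitrarily large, the proposition follows. \qed

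\subsection{The proof of Proposition \ref{P2}}

Every gap vector that occurs has $h_m \le p_{N+m} \le x^2$. Lemma \ref{Lsieve} with $M = 1$ gives $r(\bd) \ll \fS(\bd)N/L^k$, and so \eqref{r2} follows from \eqref{S2}.

For \eqref{theta}, take $M := \prod_{q \le L/4} q$, and note that $M \le 4^{L/4} \le x^{1/2}$. Fix $\bd$ with $r(\bd) > 0$. Since $|G_q(\bd)| = q - \nu_q(\bd)$, we have
\[
\frac{1}{M}\left(\frac{M}{\phi(M)}\right)^m\fS_M(\bd) = \frac{\fS(\bd)}{\prod_{q \mid M}|G_q(\bd)|}.
\]
Choose $n$ uniformly among the elements of $\cN$ with $\bd(n) = \bd$, and let $W := p_n \bmod M$. By Lemma \ref{Lsieve}, each value of $W$ has probability at most
\[
\frac{R(\bd)}{r(\bd)\prod_{q \mid M}|G_q(\bd)|}, \qquad \text{where} \quad R(\bd) := c'\fS(\bd)\frac{N}{L^k}
\]
and $c'$ depends only on $m$. Applying (E4), (E2) and (E1) in turn, we obtain
\begin{align*}
\frac{1}{2}\sum_{q \mid M}\theta_q(\bd)^2
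&\le \sum_{q \mid M}\big(\log|G_q(\bd)| - \Ent(W \bmod q)\big) \\
&\le \sum_{q \mid M}\log|G_q(\bd)| - \Ent(W) \le \log\frac{R(\bd)}{r(\bd)}.
\end{align*}

Write $|\bd| := d_1 + \cdots + d_k$. The inequality $\log t \le t$, with $t = R(\bd)e^{-|\bd|/L}/r(\bd)$, gives
\[
r(\bd)\log\frac{R(\bd)}{r(\bd)} \le R(\bd)e^{-|\bd|/L} + r(\bd)\frac{|\bd|}{L}.
\]
We sum over $\bd$. The second terms contribute $O(N)$, by \eqref{mean}. By \eqref{S2} and Cauchy--Schwarz,
\[
\sum_{\bd}\fS(\bd)e^{-|\bd|/L} \le \sum_{j \ge 1} e^{1-j}\sum_{\bd \in [1,jL]^k}\fS(\bd) \ll L^k,
\]
so the first terms also contribute $O(N)$. This proves \eqref{theta}. \qed

\section{Proof of Proposition 2.3}\label{S5}

\subsection{An auxiliary lemma}

We need to know that only a small proportion of the primes can be denominators of fractions near any one point.

\begin{Lem}\label{Lfractions}
Let $\alpha$ be real and let $2 \le Q \le H$. Let $J$ be the number of primes $q \le Q$ for which there is an integer $a_q$ with $q \nmid a_q$ and $|\alpha - a_q/q| \le 1/H$. Then
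\[
J \ll 1 + \pi(Q)(Q/H)^{1/4}.
\]
\end{Lem}

\begin{proof}
We may assume that $Q$ is large and that $J \ge 2$. Put $\delta := Q/H$. Consider the lattice $\{(u,u\alpha - v) : u,v \in \Z\}$, which has determinant $1$, and the rectangle $[-Q,Q] \times [-2\delta,2\delta]$.

Each of our primes gives a lattice point $(q,q\alpha - a_q)$, whose second coordinate is at most $\delta$ in absolute value. Two different primes give linearly independent points, since the fractions $a_q/q$ are distinct. Hence the lattice points in the rectangle have a convex hull of area $S$, where $1/2 \le S \le 8\delta Q$. By Pick's theorem there are at most $2S + 2 \le 6S$ of these points. It follows that the set
\[
U := \{1 \le u \le Q : \|u\alpha\| \le 2\delta\}
\]
has $O(\delta Q)$ elements.

If $q < q'$ are two of our primes, then $q' - q \in U$. We now use Lemma \ref{Lsieve}, with $Q$ in place of $x$, and \eqref{S2}, both in the case $m = 2$. They give
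\[
\binom{J}{2} \ll \frac{Q}{(\log Q)^2}\sum_{u \in U}(1 + \fS(u)) \ll \frac{Q}{(\log Q)^2}|U|^{1/2}Q^{1/2} \ll \delta^{1/2}\pi(Q)^2.
\]
Taking square roots completes the proof.
\end{proof}

\subsection{The proof of Proposition \ref{P3}}

Let $\Theta \subseteq (\mathbb{R}/\Z)^k$ be the set of points $\xi/q$ in the statement. They are distinct. Put $\rho := 1 + \pi(Q)(Q/H)^{1/4}$.

A cube of side $1/H$ contains $O(1)$ points of $\Theta$ with any given denominator $q$, and each point of $\Theta$ has a nonzero coordinate. Applying Lemma \ref{Lfractions} to each coordinate of the centre of the cube, we see that the cube contains $O(\rho)$ points of $\Theta$.

The weight $\omega(\bd) := \prod_{i}\max(0,1 - |d_i|/(2H))$ on $\Z^k$ is at least $2^{-k}$ on $[1,H]^k$. Its Fourier transform is a product of Fej\'er kernels, so
\[
0 \le \hat\omega(\alpha) \ll H^k\prod_{i=1}^k (1 + H\|\alpha_i\|)^{-2}.
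\]
Dividing the torus into cubes of side $1/H$, we deduce that $\sum_{\alpha' \in \Theta}\hat\omega(\alpha - \alpha') \ll \rho H^k$ for every $\alpha$. Hence, for any complex numbers $y_\alpha$,
\[
\sum_{\bd \in [1,H]^k}\Bigg|\sum_{\alpha \in \Theta} y_\alpha e(\alpha\cdot\bd)\Bigg|^2
\le 2^k\sum_{\alpha,\alpha' \in \Theta}|y_\alpha y_{\alpha'}|\,\hat\omega(\alpha - \alpha')
\ll \rho H^k\sum_{\alpha \in \Theta}|y_\alpha|^2.
\]
In the last step we used $2|y_\alpha y_{\alpha'}| \le |y_\alpha|^2 + |y_{\alpha'}|^2$. The proposition follows, because a matrix and its transpose have the same operator norm. \qed

\section{A lower bound}\label{S6}

We complete the proof of Theorem \ref{T1} by showing that equidistribution fails once $Q$ reaches any fixed multiple of $\log x$, however small. The reason is that prime gaps are positive, and the Fourier transform of a probability measure on a half-line cannot vanish on an interval.

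\begin{Prop}
For every $c > 0$ there is a constant $\kappa > 0$ such that, for all large $x$ and all $Q \ge c\log x$,
\[
\frac{1}{\pi(Q)}\sum_{q \le Q}\Delta(x;q) \ge \kappa.
\]
\end{Prop}

\begin{proof}
Suppose not. Then there is a sequence of pairs $(x,Q)$, with $x \to \infty$ and $Q \ge cL$, along which the average tends to zero. We may assume that $L/Q$ tends to a limit $\tau \in [0,1/c]$.

Let $\sigma_x$ be the distribution of $(p_{n+1} - p_n)/L$ for $n \le N$. These measures are tight by \eqref{mean}. We may therefore also assume that they converge weakly to a probability measure $\sigma$ on $[0,\infty)$. Then
\[
\Phi_x(t) := \int e(tu)\,d\sigma_x(u) \longrightarrow \Phi(t) := \int e(tu)\,d\sigma(u),
\]
uniformly for $t$ in any bounded real interval.

For a prime $q$, the mean value of $e((a_2 - a_1)/q)$ over all patterns is $(q-1)^{-2}$. At most $m$ strings contain the prime $q$. Hence
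\begin{equation}\label{Phi}
|\Phi_x(L/q)| \le \Delta(x;q) + \frac{1}{(q-1)^2} + \frac{m}{N}.
\end{equation}

Fix $y \in (0,1)$. By the prime number theorem, for each fixed $\delta \in (0,y)$ the interval $((y-\delta)Q,yQ]$ contains a positive proportion of the primes up to $Q$. We can therefore choose primes $q$, along our sequence, with $q/Q \to y$ and $\Delta(x;q) \to 0$. By \eqref{Phi}, $\Phi(\tau/y) = 0$.

If $\tau = 0$, this contradicts $\Phi(0) = 1$. If $\tau > 0$, then $\Phi$ vanishes on $(\tau,\infty)$. Since $\sigma$ is supported on $[0,\infty)$, the integral defining $\Phi$ is continuous for $\operatorname{Im} t \ge 0$ and holomorphic for $\operatorname{Im} t > 0$. By Schwarz reflection across $(\tau,\infty)$ and the identity theorem, $\Phi$ vanishes identically. This again contradicts $\Phi(0) = 1$.
\end{proof}

\section{Concluding remarks}

We have not proved \eqref{conj} for any particular modulus, and our exceptional moduli may vary with $x$. Theorem \ref{T2}(a) does, however, imply that
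\[
\sum_{q \text{ prime}} \Big(\liminf_{x \to \infty}\Delta(x;q)\Big)^2 \le 2K_m.
\]
In particular, if the limiting frequencies of the patterns exist, then they approach the uniform distribution in total variation as $q \to \infty$ through the primes, with no exceptions.

Removing the exceptional moduli altogether would need information of another kind. Apart from the values of the constants, our upper bounds use only a sieve upper bound and a bound for the mean gap. Both survive if we divide the integers into long intervals, and keep from the $j$th interval only the primes congruent to $(-1)^j$ modulo $4$. For that subset the analogue of \eqref{conj} is false when $q = 4$. A similar example appears in \cite[Section 3]{M}.

Finally, \eqref{general} holds for every set $\cN$. By \cite[Theorem 3.3]{M}, for any fixed $\eta > 0$, a positive proportion of the strings satisfy $p_{n+m-1} - p_n \le \eta\log x$. These short strings are therefore also equidistributed modulo almost all primes $q \le Q$, whenever $Q \to \infty$ and $Q = o(\log x)$.

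\end{document}
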